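# Random wave asymptotics for the eigenfunctions of rough Schrödinger operators on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator $-\Delta+\xi$ on the two-dimensional sphere, where $\xi$ is an isotropic Gaussian field with angular power spectrum of order $L^{-\alpha}$; the case $\alpha=0$ includes white noise. For $0\le\alpha<1$ we prove that, almost surely, the entire sequence of eigenfunctions satisfies Berry's random wave conjecture. For $\alpha>1$, no subsequence does. Below this threshold, the eigenfunctions are quantum uniquely ergodic, their nodal domains follow the Nazarov–Sodin law, and the excursion sets of their dominant Fourier components obey the Gaussian kinematic formula at every level. For the same fixed operator, the eigenvalue spacings follow the law of the Gaussian Orthogonal Ensemble, and eigenfunctions in the bulk have suprema of subpolynomial size.

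## 1. Introduction

### 1.1. Motivations and general framework

Let $\mu$ be the uniform probability measure on $S^2$, and let $\{Y_{\ell m}\}$ be real spherical harmonics, orthonormal in $L^2(\mu)$. The eigenspace $\mathcal E_\ell$ of $-\Delta$ with eigenvalue $\lambda_\ell=\ell(\ell+1)$ has dimension $n=2\ell+1$, and $\Pi_\ell$ denotes the projection onto it.

Write $A_h(f)=\{f\ge h\}$ for an excursion set. Its Lipschitz–Killing curvatures $\mathcal L_2,\mathcal L_1,\mathcal L_0$ are its area, half its boundary length, and its Euler–Poincaré characteristic. For the isotropic Gaussian element $T_\ell$ of $\mathcal E_\ell$ with unit variance, Marinucci and Vadlamani [MV, Corollary 4] obtain from the Gaussian kinematic formula that the expected curvatures of $A_h(T_\ell)$ are, respectively,

$$
4\pi(1-\Phi(h)),\qquad \pi\sqrt{\lambda_\ell/2}\;e^{-h^2/2},\qquad 2(1-\Phi(h))+\lambda_\ell h\phi(h). \tag{1}
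$$

Here $\phi$ and $\Phi$ are the standard Gaussian density and distribution function.

One motivation for such formulae, recalled in [MV], is Berry's conjecture [Be]: an individual high-energy eigenfunction of a chaotic system should look like a Gaussian random wave. Related conjectures predict equidistribution [RS], subpolynomial suprema [IS], a universal density of nodal domains [BS], and random matrix statistics for the eigenvalues [BGS]. Berry's conjecture was given a precise form, through local weak limits, in [ABL, In].

Gaussian behaviour or equidistribution is known for functions chosen inside large eigenspaces [Ze1, Va, NS, Bo], and equidistribution is known for Hecke eigenfunctions [Li]. Chatterjee and Galkowski [CG] obtain quantum unique ergodicity by means of nonlocal random perturbations. Random perturbations that depend on the semiclassical parameter yield improved bounds on suprema [IV] and results on smooth spectral statistics [Moy]. On random regular graphs, Gaussianity of almost eigenvectors was proved by Backhausz and Szegedy [BSz].

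We know of no earlier proof that all the eigenfunctions of one fixed Schrödinger operator satisfy Berry's conjecture. We give such a proof here, for almost every realization of the potential

$$
\xi=\sum_{L\ge0}\sum_{|m|\le L}a_{Lm}Y_{Lm},\qquad a_{Lm}\sim N(0,C_L)\ \text{independent}.
$$

**Condition 1.** There are constants $\alpha\ge0$ and $c_0,d_0>0$ such that $c_0\le(1+L)^\alpha C_L\le d_0$ for all $L$.

Let $\xi_K$ be the part of $\xi$ of degree at most $K$, and set

$$
\mathbf H_K=-\Delta+\xi_K+c_K,\qquad c_K=\sum_{L=1}^K\frac{(2L+1)C_L}{\lambda_L}=O(\log K).
$$

Our operator $\mathbf H$ is the norm resolvent limit of $\mathbf H_K$ along powers of two. For $\alpha>0$ the constants $c_K$ converge, so no renormalization is involved. For white noise, $\mathbf H$ is the continuous Anderson Hamiltonian; see [AC, Mou, BDM] for its construction and Weyl law.

### 1.2. Main results

By a *high-energy sequence* we mean a sequence of real eigenfunctions $\psi$ of $\mathbf H$, normalized in $L^2(\mu)$, whose eigenvalues $\Lambda$ tend to infinity. To each $\psi$ we attach the multipole $\ell\sim\sqrt\Lambda$ for which $\lambda_\ell$ is closest to $\Lambda$. With $o$ the North Pole, put

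$$
\psi_R(y)=\psi\big(R\exp_o(y/\ell)\big),\qquad R\in SO(3),\ y\in\mathbb R^2 .
$$

Berry's field $\mathcal B$ is the centred Gaussian field on $\mathbb R^2$ with covariance $J_0(|y-y'|)$.

**Definition 2.** A high-energy sequence has the *random wave property* if $\psi_R$ converges in law to $\mathcal B$ in $C(\mathbb R^2)$ whenever $R$ is drawn from a fixed absolutely continuous probability measure on $SO(3)$. It is *equidistributed* if, for every classical pseudodifferential operator $\mathcal P$ of order zero, $\langle\psi,\mathcal P\psi\rangle$ converges to the Liouville average of the principal symbol of $\mathcal P$.

In this definition the potential is fixed, and only $R$ is random.

**Theorem 3.** *Under Condition 1, the following hold almost surely.*

*(a) If $0\le\alpha<1$, every high-energy sequence has the random wave property and is equidistributed.*

*(b) If $\alpha>1$, no high-energy sequence has either property.*

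Let $c_{NS}$ be the Nazarov–Sodin constant, that is, the mean number of bounded nodal domains of $\mathcal B$ per unit area.

**Theorem 4.** *Let $0\le\alpha<1$. Almost surely, along every high-energy sequence, $\psi$ has $(4\pi c_{NS}+o(1))\Lambda$ nodal domains. Moreover $\|\psi-\Pi_\ell\psi\|\to0$, and for every $h\in\mathbb R$ the sets $A_h=A_h(\Pi_\ell\psi)$ satisfy*

$$
\mathcal L_2(A_h)\to4\pi(1-\Phi(h)),\qquad \frac{\mathcal L_1(A_h)}{\ell}\to\frac{\pi}{\sqrt2}e^{-h^2/2},\qquad\frac{\mathcal L_0(A_h)}{\ell^2}\to h\phi(h). \tag{2}
$$

Thus (1) holds to leading order with no expectation taken. The curvatures are evaluated on $\Pi_\ell\psi$ because $\psi$ itself is not $C^2$.

The large eigenvalues form clusters $\Lambda_{\ell,1}\le\dots\le\Lambda_{\ell,n}$ around the points $\lambda_\ell$. In terms of Wigner's $3j$ coefficients, define

$$
\sigma_\ell^2=n\sum_L(2L+1)C_L\begin{pmatrix}\ell&\ell&L\\0&0&0\end{pmatrix}^2,\qquad x_{\ell,j}=\frac{\Lambda_{\ell,j}-\lambda_\ell}{\sigma_\ell}.
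$$

Let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. Let $p_{\rm GOE}$ be the Gaudin–Mehta law, that is, the law of a typical gap of the $\mathrm{Sine}_1$ process with unit intensity.

**Theorem 5.** *Let $0\le\alpha<1$. Almost surely, as $\ell\to\infty$, the empirical law of the $x_{\ell,j}$ converges to $\rho$, and:*

*(a) for every $\varepsilon>0$, eventually all normalized eigenfunctions with $|x_{\ell,j}|\le2-\varepsilon$ satisfy $\|\psi\|_\infty\le\Lambda^\varepsilon$;*

*(b) the empirical law of the spacings $n\rho(x_{\ell,j})(x_{\ell,j+1}-x_{\ell,j})$, $1\le j<n$, converges to $p_{\rm GOE}$.*

The chaotic behaviour here is caused by the potential, which is a distribution. We make no claim about the original conjectures for smooth chaotic systems, nor about the critical value $\alpha=1$.

### 1.3. Plan of the paper

Section 2 collects background material. In Section 3 we reduce $\mathbf H$ near $\lambda_\ell$ to an $n\times n$ matrix. A lower bound on Gaunt integrals shows that, for $\alpha<1$, a fixed proportion of this matrix is an independent GOE. Section 4 proves Theorem 3 by a volume argument for almost eigenvectors. Section 5 proves Theorem 4; for (2), the key point is that the local limit already accounts for all the complex zeros allowed by Bézout's theorem. Section 6 proves Theorem 5, and the Appendix constructs $\mathbf H$.

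## 2. Background: spherical harmonics and random matrices

An event has *overwhelming probability* if its complement has probability $O(n^{-k})$ for every $k$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for each $\varepsilon>0$ we have $|X|\le n^\varepsilon Y$ with overwhelming probability; for operators, $|X|$ is the operator norm. By the Borel–Cantelli lemma, such bounds hold almost surely for all large $\ell$. When a quantity depends on a parameter with Lipschitz constant $n^{O(1)}$, we make these bounds uniform by a net argument without further comment.

### 2.1. Spherical harmonics and the operator

The functions $e_x=\sqrt nP_\ell(\langle x,\cdot\rangle)$ are unit vectors in $\mathcal E_\ell$. They satisfy $\langle e_x,e_{x'}\rangle=P_\ell(\langle x,x'\rangle)$, and $u(x)=\sqrt n\langle e_x,u\rangle$ for $u\in\mathcal E_\ell$.

The function $u_R$ extends to an entire function on $\mathbb C^2$. With $Z=\exp_o(z/\ell)$, Schur orthogonality and the addition formula give $\int|u_R(z)|^2dR=\|u\|^2P_\ell(Z\cdot\bar Z)$. For bounded $z$ we have $Z\cdot\bar Z=1+O(\ell^{-2})$, and $P_\ell(\cosh s)\le e^{\ell|s|}$. The mean value inequality then yields

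$$
\int_{SO(3)}\sup_{z\in\mathbb C^2,\ |z|\le\kappa}|u_R(z)|^2\,dR\le C_\kappa\|u\|^2. \tag{3}
$$

The following facts are proved in the Appendix.

**Proposition 6.** *Almost surely, $\mathbf H_K$ converges in the norm resolvent sense, along powers of two, to a semibounded self-adjoint operator $\mathbf H$ with compact resolvent. There is a random $C<\infty$ such that, for dyadic $K\ge C$:*

*(i) if $\Lambda$ is the $j$th eigenvalue of $\mathbf H$, the $j$th eigenvalue of $\mathbf H_K$ differs from it by at most $CK^{-1/6}(1+|\Lambda|)$;*

*(ii) each normalized eigenfunction $\psi$ with eigenvalue $\Lambda\ge1$ is continuous, and there is $\psi'\in H^1$ with*

$$
\|\psi'\|_{C^{1/3}}\le C\Lambda^{3/2},\qquad\|\psi-\psi'\|_\infty+\|(\mathbf H_K-\Lambda)\psi'\|_{H^{-1}}\le CK^{-1/6}\Lambda^{3/2};
$$

*(iii) each nodal domain of such a $\psi$ has area at least $1/(C\Lambda)$.*

### 2.2. Gaussian matrices

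Let $\rho_s$ be the semicircle law of variance $s$, let $m_s(z)=\int(x-z)^{-1}\rho_s(dx)$, and write $m=m_1$. For a symmetric matrix $B$, put $m_B(z)=n^{-1}\operatorname{Tr}(B-z)^{-1}$. The letter $W$ denotes a GOE matrix with $\mathbb EW_{ij}^2=(1+\delta_{ij})/n$. We use four known results.

**(R1)** [Tr, Theorem 4.1]. A centred symmetric Gaussian matrix $S$ of dimension $n^{O(1)}$ satisfies $\|S\|\prec\|\mathbb ES^2\|^{1/2}$.

**(R2)** [BBH, Theorems 2.8 and 2.10]. Let $S$ be such a matrix, of dimension $n$, with $\mathbb ES^2=I$. Let $v(S)^2$ be the norm of the covariance matrix of its entries. Then

$$
\|\mathbb E(S-z)^{-1}-m(z)I\|\le v(S)^2(\operatorname{Im}z)^{-5}.
$$

Two independent such matrices with $v=o((\log n)^{-3/2})$ converge strongly to a free semicircular pair: the normalized trace and the norm of every polynomial in them converge almost surely.

For the last two results, let $0<b<\beta<1$ and $t=n^{-b}$. Let $B$ be deterministic, with $\|B\|\le n$ and

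$$
c\le\operatorname{Im}m_B(z)\le C\qquad\text{for }|\operatorname{Re}z-E|\le c,\quad n^{-\beta}\le\operatorname{Im}z\le10.
$$

Let $\omega(z)$ be the unique solution of $\omega=z+tm_B(\omega)$ in the upper half-plane.

**(R3)** [BHY, Theorem 2.1]. Fix $\varepsilon>0$ and a unit vector $q$. With overwhelming probability, uniformly for $|\operatorname{Re}z-E|\le c/2$ and $n^{4\varepsilon-1}\le\operatorname{Im}z\le1/2$,

$$
\big|\langle q,(B+\sqrt tW-z)^{-1}q\rangle-\langle q,(B-\omega)^{-1}q\rangle\big|\le\frac{n^{2\varepsilon}}{\sqrt{n\operatorname{Im}z}}\operatorname{Im}\langle q,(B-\omega)^{-1}q\rangle .
$$

**(R4)** [LSY, Theorem 2.2]. Centre the eigenvalues of $B+\sqrt tW$ at $E$ and multiply them by $\frac n\pi\operatorname{Im}m_B(\omega(E+i0))$. All correlation functions of the resulting point process converge vaguely to those of $\mathrm{Sine}_1$.

## 3. Reduction to a single multipole

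### 3.1. The effective matrix

Until the Appendix, $K$ is the power of two in $[n^{100},2n^{100})$. Write $\Pi=\Pi_\ell$ and $Q=1-\Pi$, and define

$$
D=|-\Delta-\lambda_\ell|+n,\qquad\hat V=D^{-1/2}VD^{-1/2},
$$

where a function $V$ acts by multiplication.

**Lemma 7.** *Let $V$ be a centred isotropic Gaussian field of degree at most $K$, with angular power spectrum bounded by $\varsigma^2$. Then $\|\hat V\|\prec\varsigma n^{-1/2}$.*

*Proof.* Let $D_k$ be the eigenvalue of $D$ on $\mathcal E_k$, and let $G$ be the truncation of $D^{-1/2}$ to degrees at most $K^2$. For a unit vector $f$,

$$
\mathbb E\|GVGf\|^2\le\varsigma^2\sum_{k\le K^2}\frac1{D_k}\sum_m\|Y_{km}Gf\|^2=\varsigma^2\|Gf\|^2\sum_{k\le K^2}\frac{2k+1}{D_k}\le\frac{C\varsigma^2\log n}{n}.
$$

Hence (R1) bounds $GVG$. The remainder is negligible, because $\|V\|_\infty\prec\varsigma K$ and $\|D^{-1/2}-G\|\le CK^{-2}$. ∎

For real $s$ with $|s|\le3n/4$, write

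$$
-\Delta+V-\lambda_\ell-s=D^{1/2}(\mathsf J_s+\hat V)D^{1/2},\qquad\mathsf J_s=D^{-1}(-\Delta-\lambda_\ell-s).
$$

On the range of $Q$ we have $|\mathsf J_s|\ge1/10$ for large $n$. If $\|\hat V\|\le1/20$, then $Q(\mathsf J_s+\hat V)Q$ has an inverse $\Gamma$ on that range, with $\|\Gamma\|\le20$. Extend $\Gamma$ by zero and define the Schur complement

$$
F_V(s)=\Pi V\Pi-n\,\Pi\hat V\Gamma\hat V\Pi .
$$

Set $F_V=0$ if $\|\hat V\|>1/20$. Since $\|\partial_s\mathsf J_s\|\le1/n$, the fields of Lemma 7 with $\varsigma=O(1)$ satisfy, uniformly in $s,s'$,

$$
\|\Pi V\Pi\|\prec\sqrt n,\qquad\|F_V(s)-\Pi V\Pi\|\le20n\|\hat V\|^2\prec1,\qquad\|F_V(s)-F_V(s')\|\prec\frac{|s-s'|}n. \tag{4}
$$

Let $F=F_{\xi_K}$. By (4), the $j$th eigenvalue of $F(s)$ is a contraction as a function of $s$. We denote its fixed point by $s_j$.

**Proposition 8.** *Almost surely, for large $\ell$, the operator $\mathbf H$ has exactly $n$ eigenvalues within $2n/3$ of $\lambda_\ell$, namely*

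$$
\Lambda_{\ell,j}=\lambda_\ell+c_K+s_j+O(n^{-10}).
$$

*Let $\psi$ be a normalized eigenfunction whose eigenvalue $\lambda_\ell+c_K+s$ is one of these, and let $u=\Pi\psi$. Then, for each fixed $\kappa$,*

$$
\|(F(s)-s)u\|\le n^{-5},\qquad\|\psi-u\|_\infty\le n^{o(1)},\qquad\int\sup_{|y|\le\kappa}|(\psi-u)_R(y)|^2dR\le n^{-1+o(1)}. \tag{5}
$$

These intervals cover a half-line, so all large eigenvalues are accounted for. The last bound includes $\|\psi-u\|\to0$.

*Proof.* The multiplicity of $\lambda_\ell+c_K+s$ as an eigenvalue of $\mathbf H_K$ is $\dim\ker(F(s)-s)$. The first claim therefore follows from Proposition 6(i).

For (5), Proposition 6(ii) allows us to replace $\psi$ by $\psi'$. Take $V=\xi_K$. Since $1-\Delta\le CnD$, we have $(\mathsf J_s+\hat V)D^{1/2}\psi'=e$ with $\|e\|\le n^{-10}$. Put $u=\Pi\psi'$ and $r=Q\psi'$. The two components of this equation give

$$
D^{1/2}r=\Gamma(e-\sqrt n\,\hat Vu),\qquad(F(s)-s)u=\sqrt n\,\Pi(1-\hat V\Gamma)e .
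$$

This proves the first bound, and also $\|D^{1/2}r\|\le n^{o(1)}$.

We have $\|r\|_{C^{1/3}}\le Cn^3$. With $\tau=n^{-30}$, it follows that $\|r-e^{\tau\Delta}r\|_\infty\le1$, while

$$
\|e^{\tau\Delta}r\|_\infty^2\le\|D^{1/2}r\|^2\sum_k\frac{(2k+1)e^{-2\tau\lambda_k}}{D_k}\le n^{o(1)}.
$$

This is the second bound.

The same Hölder estimate and the Brezis–Gallouët–Wainger inequality give

$$
\sup_{|y|\le\kappa}|r_R(y)|\le C\sqrt{\log n}\,\|r_R\|_{H^1(|y|<2\kappa)}+n^{-1}.
$$

The mean square of the last norm is at most $C(\|r\|^2+\ell^{-2}\|\nabla r\|^2)\le Cn^{-1}\|D^{1/2}r\|^2$. The third bound follows. ∎

### 3.2. Gaunt integrals and the GOE component

Put $\tau_L=n\left|\begin{pmatrix}\ell&\ell&L\\0&0&0\end{pmatrix}\right|$. This vanishes unless $L=2k$ with $0\le k\le\ell$.

**Lemma 9.** *The matrices $\mathsf T_{Lm}=\tau_L^{-1}\Pi Y_{Lm}\Pi$, for $L=0,2,\dots,2\ell$, form a Hilbert–Schmidt orthonormal basis of the symmetric operators on $\mathcal E_\ell$. For other $L$, $\Pi Y_{Lm}\Pi=0$. Moreover,*

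$$
\sum_m\mathsf T_{Lm}^2=\frac{2L+1}nI,\qquad\tau_{2k}^2\ge\frac14,\qquad\tau_{2k}^2\asymp\frac n{1+k}\Big(\frac n{1+\ell-k}\Big)^{1/2}.
$$

*Proof.* By the Funk–Hecke formula,

$$
\operatorname{Tr}(\Pi Y_{Lm}\Pi Y_{L'm'})=n^2\iint P_\ell(\langle x,x'\rangle)^2Y_{Lm}(x)Y_{L'm'}(x')\,d\mu\,d\mu=\tau_L^2\delta_{LL'}\delta_{mm'} .
$$

There are $\sum_{k\le\ell}(4k+1)=n(n+1)/2$ nonzero matrices, so they form a basis. The sum $\sum_m\mathsf T_{Lm}^2$ commutes with rotations, hence is scalar, and its trace is $2L+1$.

With $\pi_k=4^{-k}\binom{2k}k$, the closed form of the $3j$ coefficient reads

$$
\tau_{2k}^2=\frac{n^2}{2\ell+2k+1}\,\frac{\pi_k^2\,\pi_{\ell-k}}{\pi_{\ell+k}}.
$$

The sequence $\pi_k\asymp(1+k)^{-1/2}$ is decreasing and satisfies $\pi_k^2\ge1/(4k+1)$. Both estimates follow. ∎

For the part $\xi_{\mathcal S}$ of $\xi$ with degrees in a set $\mathcal S$, the matrix $\mathbb E(\Pi\xi_{\mathcal S}\Pi)^2$ is therefore scalar, of order

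$$
\sum_{k\le\ell,\ 2k\in\mathcal S}(1+k)^{-\alpha}\Big(\frac n{1+\ell-k}\Big)^{1/2}. \tag{6}
$$

Assume now $\alpha<1$. Then $\sigma=\sigma_\ell\asymp n^{(1-\alpha)/2}$, and $M=\sigma^{-1}\Pi\xi\Pi$ satisfies $\mathbb EM^2=I$.

By a *GOE component of size $t$* we mean an isotropic Gaussian field $\zeta$ whose angular power spectrum is

$$
\frac{2t\sigma^2}{n\tau_L^2}\le\frac{8t\sigma^2}n\qquad(L=0,2,\dots,2\ell), \tag{7}
$$

and zero at other multipoles. By Lemma 9, $\sigma^{-1}\Pi\zeta\Pi=\sqrt tW$ with $W$ a GOE matrix.

By Condition 1, there is a constant $t_*\in(0,1/2)$ such that (7) is at most $C_L$ whenever $t\le t_*$. On an enlarged probability space we can thus write $\xi_K=V+\zeta$, with $V$ and $\zeta$ independent, isotropic and Gaussian. Then

$$
M=A_t+\sqrt tW,\qquad A_t=\sigma^{-1}\Pi V\Pi .
$$

**Lemma 10.** *Let $\beta_0=(1-\alpha)/24$. Uniformly for $t\le t_*$, deterministic unit vectors $q$, and bounded $z$ with $\operatorname{Im}z\ge n^{-\beta_0}$,*

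$$
\langle q,(A_t-z)^{-1}q\rangle-m_{1-t}(z)=O_\prec(n^{-\beta_0}). \tag{8}
$$

*For fixed $t>0$, the pair $(A_t/\sqrt{1-t},W)$ converges strongly to a free semicircular pair.*

*Proof.* We have $\mathbb EA_t^2=(1-t-t/n)I$. By (6), the multipoles $L\le n^{3/4}$ contribute $O(n^{-6\beta_0})$ to this scalar. Let $S$ be the remaining part of $A_t$, normalized so that $\mathbb ES^2=I$. By (R1) and Lemma 9,

$$
A_t=\sqrt{1-t}\,S+O_\prec(n^{-3\beta_0}),\qquad v(S)^2\le C\max_{L>n^{3/4}}\frac{C_L\tau_L^2}{\sigma^2}\le Cn^{-1/2}.
$$

Strong convergence follows from (R2). As a function of the underlying standard Gaussian variables, $\langle q,(S-z)^{-1}q\rangle$ has Lipschitz constant at most $v(S)(\operatorname{Im}z)^{-2}$. Gaussian concentration, (R2) and the resolvent identity give (8). ∎

In particular, $\|M\|\to2$ and the spectral distribution of $M$ converges to $\rho$, almost surely. Together with (4) and Proposition 8, this proves the first assertion of Theorem 5.

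## 4. Weak convergence

### 4.1. Almost eigenvectors

Keep $\alpha<1$, fix $t=t_*$, and write $A=A_t$. For $E=2\cos\theta$ with $0\le\theta\le\pi$, put

$$
m_E=-e^{-i\theta},\qquad\omega=E+tm_E=e^{i\theta}+(1-t)e^{-i\theta},\qquad\Sigma_E=t|A-\omega|^{-2}.
$$

The point $\omega$ lies on an ellipse with foci $\pm2\sqrt{1-t}$. Hence, almost surely for large $\ell$, $c\le\Sigma_E\le C$ with deterministic constants. Let $\gamma_E$ be the Gaussian measure $N(0,\Sigma_E/n)$ on $\mathcal E_\ell$.

The quadratic equation for $m_{1-t}$ gives $m_{1-t}(\omega)=m_E$. Recall also that

$$
\int\log|x-z|\,\rho_s(dx)=-\log|m_s(z)|+\tfrac s2\operatorname{Re}\big(m_s(z)^2\big).
$$

With $U=E^2/4-1/2=\int\log|x-E|\rho(x)\,dx$, we obtain

$$
\int\frac{t\,\rho_{1-t}(dx)}{|x-\omega|^2}=1,\qquad\frac1n\log|\det(A-\omega)|\to(1-t)U\quad\text{a.s.} \tag{9}
$$

Indeed, the first integral equals $t\operatorname{Im}m_E/\operatorname{Im}\omega$ for $|E|<2$, and the endpoints follow by continuity.

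We next show that every almost eigenvector of $M$ is typical for one of the measures $\gamma_E$. The idea of excluding atypical almost eigenvectors by counting them comes from [BSz]. In our setting the count is an explicit Gaussian integral.

**Proposition 11.** *Let $\Psi=\Psi_\ell:\mathcal E_\ell\to\mathbb R$ be deterministic $1$-Lipschitz functions such that $\int\Psi\,d\gamma_E\to0$ almost surely, for each $E\in[-2,2]$. For every $\varepsilon>0$ there is $\eta>0$ with the following property. Almost surely, for large $\ell$, we have $|\Psi(u)|\le\varepsilon$ for all unit vectors $u$ such that $\|(M-x)u\|\le\eta^2/2$ for some $x\in[-2,2]$.*

*Proof.* Using a finite grid, it suffices to fix $E$ and consider unit vectors with

$$
\|(M-E)u\|\le\eta^2. \tag{10}
$$

The constants below do not depend on $E$, $\varepsilon$ or $\eta$. All assertions hold almost surely for large $\ell$.

*Step 1: a constraint on $u$.* Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to one within $\eta$ of $E$, and zero beyond $2\eta$. The pair $M$, $(W-\sqrt tM)/\sqrt{1-t}$ converges strongly to a free semicircular pair. Compressing a semicircular element by a free projection of trace $p$ gives an element of norm $2\sqrt p$. Hence

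$$
\|\chi(M)(W-\sqrt tM)\chi(M)\|\le C\sqrt\eta .
$$

By (10), $\|u-\chi(M)u\|\le\eta$. Since $E-A=E-M+\sqrt tW$, it follows that

$$
a(u):=\langle u,(E-A)u\rangle=tE+O(\sqrt\eta).
$$

Choose $C_1$ so that $|a(v)-tE|\le C_1\sqrt\eta$ for every $v$ within $2\sqrt\eta$ of such a $u$.

*Step 2: an upper bound.* Let $g$ be the density of $N(0,\eta^2I/n)$. Define

$$
\mathcal A=\Big\{v:\ \big|\|v\|-1\big|\le2\sqrt\eta,\ \ |a(v)-tE|\le C_1\sqrt\eta,\ \ |\Psi(v)|\ge\frac\varepsilon2\Big\},\qquad\Xi=\int_{\mathcal A}g((M-E)v)\,dv .
$$

The set $\mathcal A$ depends only on $A$. The vector $Wv$ has covariance $(\|v\|^2I+vv^{T})/n$. Thus $\mathbb E[g((M-E)v)\mid A]$ is the density at $(E-A)v$ of a centred Gaussian vector with covariance $((t\|v\|^2+\eta^2)I+tvv^T)/n$. For $v\in\mathcal A$, it equals

$$
\Big(\frac n{2\pi t}\Big)^{n/2}\exp\Big\{-\frac n{2t}\Big(\|(E-A)v\|^2-\frac{a(v)^2}2\Big)+O(n\sqrt\eta)\Big\}.
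$$

Now

$$
\|(A-\omega)v\|^2=\|(E-A)v\|^2-tEa(v)+t^2\|v\|^2 .
$$

On $\mathcal A$, therefore,

$$
\|(E-A)v\|^2-\frac{a(v)^2}2=\|(A-\omega)v\|^2+2t^2U+O(\sqrt\eta).
$$

The density of $\gamma_E$ is $(n/2\pi t)^{n/2}|\det(A-\omega)|\exp\{-\frac n{2t}\|(A-\omega)v\|^2\}$. By (9),

$$
\mathbb E[\Xi\mid A]\le\gamma_E(\mathcal A)\,e^{-nU+Cn\sqrt\eta}.
$$

Gaussian concentration gives $\gamma_E(\mathcal A)\le2e^{-c\varepsilon^2n}$. The event $\Xi>n^2\mathbb E[\Xi\mid A]$ has probability at most $n^{-2}$, which is summable. Hence

$$
\Xi\le\exp\{-n(U+c\varepsilon^2-C\sqrt\eta)\}. \tag{11}
$$

*Step 3: a lower bound.* Suppose that $u$ satisfies (10) and $|\Psi(u)|>\varepsilon$. If $4\sqrt\eta\le\varepsilon$, the ball of radius $2\sqrt\eta$ about $u$ lies in $\mathcal A$. Pairing $u+w$ with $u-w$ gives

$$
\Xi\ge e^{-n\eta^2/2}\int_{\|w\|\le2\sqrt\eta}g((M-E)w)\,dw .
$$

Put $G=(M-E)^2+\eta$. The integrand is at least $(\det G)^{-1/2}$ times the density of $N(0,\eta^2G^{-1}/n)$. Under this law $\mathbb E\|w\|^2\le\eta$, so the ball has probability at least $3/4$. Since $\operatorname{Im}m\le1$,

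$$
\frac1{2n}\log\det G\to\int\log|x-E-i\sqrt\eta|\,\rho(x)\,dx\le U+\sqrt\eta .
$$

Thus $\Xi\ge\exp\{-n(U+2\sqrt\eta)\}$. This contradicts (11) when $\eta$ is small enough in terms of $\varepsilon$. ∎

### 4.2. Proof of Theorem 3(a)

Resolvent functions span a dense subspace of $C_0(\mathbb R)$. Hence (8), (9) and polarization give, for each $E$, almost surely,

$$
\sup_{x,x'\in S^2}\big|\langle e_x,\Sigma_Ee_{x'}\rangle-P_\ell(\langle x,x'\rangle)\big|\to0 .
$$

Here $\langle e_x,\Sigma_Ee_{x'}\rangle$ is the covariance of $u(x)$ and $u(x')$ under $\gamma_E$. By the Mehler–Heine formula, the covariance of $u_R$ tends to $J_0(|y-y'|)$, uniformly in $R$. Since $\Sigma_E\le C$, the proof of (3) gives tightness, also uniformly in $R$. So, under $\gamma_E$, the field $u_R$ converges in law to $\mathcal B$ uniformly in $R$.

Let $\nu$ be a probability measure on $SO(3)$ with bounded density, and let $\mathcal G$ be a bounded Lipschitz function on $C(\{|y|\le\kappa\})$. By (3), the functional

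$$
\Psi(u)=\int\mathcal G(u_R)\,\nu(dR)-\mathbb E\,\mathcal G(\mathcal B)
$$

is Lipschitz on $\mathcal E_\ell$, uniformly in $\ell$. We have just shown that $\int\Psi\,d\gamma_E\to0$, so Proposition 11 applies to a multiple of $\Psi$.

By (4) and (5), every eigenfunction gives a unit vector $u=\Pi\psi/\|\Pi\psi\|$ with $\|(M-x)u\|\le n^{o(1)}/\sigma\to0$ for some $x$. As $\|M\|\to2$, we may move $x$ into $[-2,2]$ at a cost $o(1)$. Thus $\Psi(u)\to0$, uniformly over the cluster. The last bound in (5) allows us to replace $u$ by $\psi$.

Countably many choices of $\kappa$ and $\mathcal G$ determine convergence in law, and countably many bounded densities are dense among all densities in $L^1$. This proves the random wave property on a single event of probability one.

It remains to show that this property implies equidistribution, for any $\alpha$; compare [ABL, In]. For Haar distributed $R$, the variable $\psi_R(y)$ and its limit both have second moment one. Its square is therefore uniformly integrable. For $\chi\in C^\infty(SO(3))$ and $k\in C_c^\infty(\mathbb R^2)$, we get

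$$
\iint\chi(R)k(y)\psi_R(0)\psi_R(y)\,dy\,dR\to\int\chi\,dR\int k(y)J_0(|y|)\,dy .
$$

The left side is a matrix element of a semiclassical operator with parameter $1/\ell$. Its principal symbol at $(x,p)$ is the mean of $\chi(R)\int k(y)e^{ip\cdot Ry}dy$ over the frames $R$ at $x$. The right side is the Liouville average of that symbol.

These symbols span a dense subspace of $C(S^*S^2)$, since the Fourier transform of $k$ can approximate any continuous function on the unit circle. Because $\|\psi-\Pi\psi\|\to0$, all semiclassical measures are probability measures on $S^*S^2$. They must therefore equal the Liouville measure. ∎

### 4.3. Proof of Theorem 3(b)

Let $\alpha>1$. We use Weinstein's averaging method [We]; see also [MR] for smooth potentials.

Split $V=\xi_K$ at degree $n^{1/4}$. The lower part has supremum $O_\prec(n^{1/4})$, and Lemma 7 applies to the upper part with $\varsigma=O(n^{-1/8})$. Thus $\|\hat V\|\prec n^{-5/8}$. By (4) and (5), $u=\Pi\psi$ satisfies

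$$
\|(\Pi\xi\Pi-s)u\|\to0. \tag{12}
$$

For smooth real $f$, we have $\Pi f\Pi=f^{\rm av}\Pi$, where $f^{\rm av}$ is a self-adjoint pseudodifferential operator of order zero commuting with $\Delta$ [We]. Its principal symbol $\tilde f$ is the average of $f$ over great circles. The map $f\mapsto f^{\rm av}$ is continuous, so the sharp Gårding inequality gives, for a fixed $r$,

$$
\|\Pi f\Pi\|\le\|\tilde f\|_\infty+C\ell^{-1/2}\|f\|_{C^r}. \tag{13}
$$

As a function of the pole of the great circle, $\tilde Y_{Lm}=P_L(0)Y_{Lm}$. Hence $\tilde\xi$ has angular power spectrum $O(L^{-1-\alpha})$, and its dyadic partial sums converge uniformly, almost surely.

Fix a dyadic $K_1\ge2$. Take a dyadic $K_2\asymp n^c$, with $c>0$ so small that $\|\xi_{K_2}\|_{C^r}\prec n^{1/4}$. Apply (13) to $\xi_{K_2}-\xi_{K_1}$, and apply (6) and (R1) to $\xi-\xi_{K_2}$. We obtain, almost surely,

$$
\varepsilon(K_1):=\limsup_{\ell\to\infty}\|\Pi(\xi-\xi_{K_1})\Pi\|\to0\qquad(K_1\to\infty).
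$$

In particular, $s$ in (12) is bounded. Along a subsequence it tends to some $s_\infty$. If the sequence were equidistributed, testing with $(\xi_{K_1}^{\rm av}-s_\infty)^2$ would give

$$
\varepsilon(K_1)^2\ge\int(\tilde\xi_{K_1}-s_\infty)^2d\mu\ge P_2(0)^2\sum_ma_{2m}^2>0 .
$$

This is impossible for large $K_1$. By the end of Section 4.2, the random wave property fails as well. ∎

## 5. Asymptotics for the geometric functionals

### 5.1. Lipschitz–Killing curvatures

Local convergence does not by itself prevent many zeros or critical points from accumulating on a set of small area. We exclude this by counting complex solutions. Complex zeros of ergodic eigenfunctions were studied by Zelditch [Ze2].

**Lemma 12.** *Almost surely, the critical points of $\mathcal B$ in $\mathbb C^2$ are isolated. Let $N(\kappa)$ count, with multiplicity, those points $x+iy$ with $x\in(0,1)^2$ and $|y|<\kappa$. Then $\lim_{\kappa\to\infty}\mathbb EN(\kappa)\ge1/(2\pi)$.*

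*Proof.* Put $f_j=\partial_j\mathcal B$. At $x+iy$, the real and imaginary parts of $(f_1,f_2)$ are independent. Their covariance matrices are

$$
\int_{S^1}\vartheta\vartheta^T\cosh^2(y\cdot\vartheta)\,\frac{d\vartheta}{2\pi}\qquad\text{and}\qquad\int_{S^1}\vartheta\vartheta^T\sinh^2(y\cdot\vartheta)\,\frac{d\vartheta}{2\pi}.
$$

Both are nondegenerate for $y\ne0$, so the nonreal common zeros are almost surely isolated. No complex curve lies in $\mathbb R^2$, so all common zeros are isolated.

The first matrix dominates the second, and its eigenvalues are $e^{2|y|}(2+|y|)^{O(1)}$. Therefore

$$
\big\|\log|f_j|-|y|\big\|_{L^2(\mathbb P)}\le C\log(2+|y|). \tag{14}
$$

For $j=2$, the same bound holds conditionally on $f_1=0$.

Normalize $dd^c$ so that $dd^c\log|f_1|$ is the current $[\mathcal Z]$ of integration over $\{f_1=0\}$. Then $\mathbb E[\mathcal Z]=dd^cp$, where $p(y)=\mathbb E\log|f_1|$ is convex and equals $|y|+O(\log(2+|y|))$. In particular, $dd^cp$ has mass $O(\kappa)$ on $|y|\le\kappa$, per unit area in $x$.

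Apply the Kac–Rice formula for the area of $\mathcal Z$, followed by the Cauchy–Schwarz inequality and (14). The Jacobian is a nonnegative quadratic form in Gaussian variables, so its conditional $L^2$ and $L^1$ norms are comparable. It follows that the expected total variation of $(\log|f_2|-|y|)[\mathcal Z]$ is at most $C\log(2+|y|)$ times the mass measure of $dd^cp$.

Take a smooth $\chi(x)\ge0$ with compact support and integral one. Take a smooth radial $0\le\varphi\le1$, supported in the unit disc and equal to one near the origin, and put $\varphi_\kappa(y)=\varphi(y/\kappa)$. By the Poincaré–Lelong formula,

$$
\sum_{\nabla\mathcal B(x+iy)=0}\chi(x)\varphi_\kappa(y)=\int\log|f_2|\;dd^c(\chi\varphi_\kappa)\wedge[\mathcal Z].
$$

By stationarity, the terms containing derivatives of $\chi$ have expectation zero. Hence

$$
\mathbb EN(\kappa)\ge\int\chi(x)\,|y|\;dd^c\varphi_\kappa\wedge dd^cp-O\Big(\frac{\log\kappa}\kappa\Big).
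$$

Since $p(\kappa y)/\kappa\to|y|$ locally uniformly, the integral converges to

$$
\int\chi(x)\,|y|\;dd^c\varphi\wedge dd^c|y|=\frac1{(2\pi)^2}\int_0^\infty2\pi r\,\varphi''(r)\,dr=\frac1{2\pi}.\qquad∎
$$

The next result is deterministic.

**Proposition 13.** *Let $u\in\mathcal E_\ell$, $\ell\to\infty$, be a sequence bounded in $L^2$ such that $u_R$ converges in law to $\mathcal B$ for Haar distributed $R$. Then (2) holds for $A_h(u)$, for every $h\in\mathbb R$.*

*Proof.* By (3), the convergence holds in the space of entire functions. By Skorokhod's theorem we may assume that it is almost sure. The claim on the area is immediate.

We shall use an elementary fact twice. If $N_\ell\ge0$ and $\liminf N_\ell\ge N\ge0$ almost surely, with $N$ integrable, then $\mathbb E(N-N_\ell)_+\to0$. Consequently,

$$
\limsup\mathbb E|N_\ell-N|\le\limsup\mathbb EN_\ell-\mathbb EN. \tag{15}
$$

*Boundary length.* Let $N_\ell$ count the zeros of $z\mapsto u_R(z,0)-h$ in the strip $0<\operatorname{Re}z<1$. Define $N$ likewise for $\mathcal B$. A nonzero trigonometric polynomial of degree $\ell$ has at most $2\ell$ complex zeros per period, so $\mathbb EN_\ell\le1/\pi$.

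As in (14), the convex function $\mathbb E\log|\mathcal B(x+iy,0)-h|$ of $y$ equals $|y|+O(\log(2+|y|))$. Its Laplacian, divided by $2\pi$, is the intensity of the zeros. Thus $\mathbb EN=1/\pi$.

By Hurwitz's theorem and (15), $N_\ell$ is uniformly integrable. The real zeros of the limit are simple. Hence the number of real zeros in $(0,1)$, with or without the multiple ones, converges almost surely and in mean. By Rice's formula, the limiting mean is $e^{-h^2/2}/(\pi\sqrt2)$.

Crofton's formula expresses length as $\pi$ times the mean number of intersections with a great circle. This gives the second limit in (2).

*Euler characteristic.* By semialgebraic triviality, we may lower $h$ by an arbitrarily small amount, to a regular value, without changing $\mathcal L_0(A_h(u))$. After an arbitrarily small perturbation inside $\mathcal E_\ell$, we may also assume that $u$ is a Morse function.

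On the complex quadric $Z\cdot Z=1$, the function $u$ has at most $2\ell^2$ isolated critical points, counted with multiplicity. To see this, choose coordinates so that none lies on $Z_3=0$. Off that plane, the critical points are the common zeros of the derivatives of $u$ along the rotations about the first two axes. These derivatives have degree $\ell$, and Bézout's theorem applies.

Define $N_\ell(\kappa)$ for $u_R$ as in Lemma 12. A given critical point $Z$ is counted only if $R^{-1}\operatorname{Re}Z/|\operatorname{Re}Z|$ lies within $O_\kappa(\ell^{-2})$ of $\exp_o([0,1]^2/\ell)$. This has probability $(1+o(1))/(4\pi\ell^2)$. Therefore

$$
\limsup_\ell\mathbb EN_\ell(\kappa)\le\frac1{2\pi}\qquad\text{for every }\kappa.
$$

Isolated zeros of holomorphic maps persist under perturbation, so $\liminf N_\ell(\kappa)\ge N(\kappa)$. By Fatou's lemma, $N(\kappa)$ is integrable. Then (15) and Lemma 12 give

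$$
\lim_{\kappa\to\infty}\limsup_\ell\mathbb E|N_\ell(\kappa)-N(\kappa)|=0 .
$$

The number of real critical points of $u_R$ in $(0,1)^2$ is at most $N_\ell(\kappa)$ for every $\kappa$. It is therefore uniformly integrable.

By Morse theory, $\mathcal L_0(A_h(u))$ is the sum of the signs of the Hessian determinant over the critical points above level $h$. The corresponding sum for $u_R$ in $(0,1)^2$ converges almost surely, hence in mean, to that for $\mathcal B$. The limiting mean is the Euler characteristic density $h\phi(h)/(4\pi)$; compare (1). Multiplying by $4\pi\ell^2$ completes the proof. ∎

By Theorem 3(a) and (5), Proposition 13 applies to $u=\Pi_\ell\psi$. This proves (2).

### 5.2. Nodal domains

As in [NS], we combine local stability with a lower bound on the area of nodal domains. Let $\Theta_\ell(R)$ be the reciprocal of $\ell^2$ times the area of the nodal domain of $\psi$ containing $Ro$. Set $\Theta_\ell(R)=0$ if $\psi(Ro)=0$. The number of nodal domains equals $4\pi\ell^2\int\Theta_\ell\,dR$, and $\Theta_\ell$ is uniformly bounded by Proposition 6(iii).

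Assume again that $\psi_R\to\mathcal B$ almost surely, and let $\Omega$ be the nodal domain of $\mathcal B$ containing the origin. Every compact subset of $\Omega$ eventually lies in the corresponding domain of $\psi_R$. If $\Omega$ is bounded, it has arbitrarily small neighbourhoods on whose boundary $\mathcal B$ has the opposite sign, because zero is a regular value. Hence $\Theta_\ell\to1/|\Omega|$, both when $\Omega$ is bounded and when $|\Omega|=\infty$.

The remaining case has probability zero. An unbounded domain of finite area has a boundary of infinite length, as one sees by intersecting it with circles about the origin. On the other hand, spread the boundary length of each domain of finite area uniformly over that domain. By stationarity,

$$
\mathbb E\big[\operatorname{len}(\partial\Omega)/|\Omega|\,;\ |\Omega|<\infty\big]
$$

is at most twice the mean nodal length per unit area, which is finite.

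Thus $\int\Theta_\ell\,dR\to\mathbb E[1/|\Omega|;\ \Omega\text{ bounded}]=c_{NS}$. The proof of Theorem 4 is complete. ∎

## 6. Asymptotics for suprema and spacings

Let $\alpha<1$. The error in (4) is larger than the eigenvalue spacing, so we can no longer replace $F$ by $\Pi\xi\Pi$. Instead, we add GOE components of decreasing size, each of which controls the spectrum on a finer scale.

### 6.1. A local semicircle law

Fix a deterministic $s_0$ with $|s_0|\le2\sigma$, and write $\mathsf F(V)=F_V(s_0)/\sigma$. All estimates below are uniform in $s_0$.

Let $V$ be as in (4), and let $\zeta$ be an independent GOE component of size $t\le t_*$. By (7) and Lemma 7, $\|\hat\zeta\|\prec\sqrt t\,\sigma/n$. Replacing $V$ by $V+\zeta$ changes $\Gamma$ by $O(\|\hat\zeta\|)$. Therefore

$$
\mathsf F(V+\zeta)=\mathsf F(V)+\sqrt tW+\mathcal Y+O_\prec\big(tn^{-1/2}+\sqrt t\,n^{-1}\big), \tag{16}
$$

where

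$$
\mathcal Y=\sigma^{-1}(\Pi\zeta\mathcal R+\mathcal R^*\zeta\Pi),\qquad\mathcal R=-\sqrt n\,D^{-1/2}\Gamma\hat V\Pi .
$$

The operator $\mathcal R$ depends only on $V$. We have $\|\mathcal R\|\prec n^{-1/2}$ and $\|\mathcal Y\|\prec\sqrt{t/n}$.

**Definition 14.** A random symmetric matrix $B$ with $\|B\|\prec1$ is *$\beta$-regular* if, for every $\beta'<\beta$ and every compact $I\subset(-2,2)$, there is $c>0$ such that

$$
\sup_{\operatorname{Re}z\in I,\ n^{-\beta'}\le\operatorname{Im}z\le10}\big|\langle q,(B-z)^{-1}q\rangle-m(z)\big|\prec n^{-c}
$$

uniformly in deterministic unit vectors $q$.

Averaging over a basis gives the same bound for $m_B-m$.

**Lemma 15.** *Let $B$ be $\beta$-regular, with $0<\beta\le1$.*

*(i) If $\|B'-B\|\prec n^{-\beta}$, then $B'$ is $\beta$-regular.*

*(ii) If $t=n^{-b}$ with $0<b<\beta$, and $W$ is independent of $B$, then $B+\sqrt tW$ is $1$-regular. Moreover, with overwhelming probability,*

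$$
\omega(z)=z+t\big(m(z)+O(n^{-c})\big)\qquad(\operatorname{Re}z\in I,\ 0<\operatorname{Im}z\le1/2). \tag{17}
$$

*Proof.* For (i), the resolvent identity bounds the change in $\langle q,(B-z)^{-1}q\rangle$ by

$$
2\|B'-B\|\,\|(B-z)^{-1}q\|^2=2\|B'-B\|\,\frac{\operatorname{Im}\langle q,(B-z)^{-1}q\rangle}{\operatorname{Im}z}.
$$

For (ii), the map $\omega\mapsto z+tm_B(\omega)$ sends the closed disc of radius $tn^{-c}$ about $z+tm(z)$ into itself, if $c$ is small. It has a fixed point there, which proves (17). Now condition on $B$ and apply (R3). For $\operatorname{Im}z\ge1/2$, it is enough to use $\|\sqrt tW\|\prec\sqrt t$. ∎

Fix $k\ge2$, and put $b_1=\beta_0/2$ and $b_j=1-1/j$ for $2\le j\le k$. Decompose

$$
\xi_K=V_0+\zeta_1+\dots+\zeta_k
$$

into independent isotropic Gaussian fields, where $\zeta_j$ is a GOE component of size $n^{-b_j}$. Write $V_j=V_{j-1}+\zeta_j$.

By (4), (8) and Lemma 15(i), the matrix $\mathsf F(V_0)$ is $\beta_0$-regular. Note that $b_{j+1}<(1+b_j)/2$. By (16) and Lemma 15, we obtain inductively that

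$$
\mathsf F(V_j)\ \text{ is }\ \tfrac12(1+b_j)\text{-regular},\qquad1\le j\le k. \tag{18}
$$

Since $k$ is arbitrary, $\mathsf F(\xi_K)$ is $1$-regular.

*Proof of Theorem 5(a).* Take $s_0=0$ and $\mathsf F=\mathsf F(\xi_K)$. By (4) and (5), $u=\Pi\psi$ satisfies $\|(\mathsf F-E)u\|\le n^{-1+o(1)}$ for some $E$ in a fixed compact subset of $(-2,2)$. For $\beta<1$ and $z=E+in^{-\beta}$, regularity gives, uniformly in $x$ and $E$,

$$
|u(x)|\le\sqrt n\,\|(\mathsf F-\bar z)^{-1}e_x\|\,\|(\mathsf F-z)u\|\le Cn^{(1-\beta)/2}.
$$

Take $\beta$ close to one and use the second bound in (5). ∎

### 6.2. Eigenvalue spacings

Take $k=10$ above, and put

$$
V=V_9,\qquad\zeta=\zeta_{10},\qquad t=n^{-9/10},\qquad B=\mathsf F(V),\qquad B_t=B+\sqrt tW .
$$

By (18), $B$ is $17/18$-regular. The bound $\|\mathcal Y\|\prec n^{-19/20}$ still exceeds the spacing. However, $\mathcal Y$ moves the eigenvalues by much less than this.

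**Lemma 16.** *Let $I\subset(-2,2)$ be compact. The $j$th eigenvalues of $B_t$ and of $\mathsf F(\xi_K)$ differ by $O_\prec(n^{-21/20})$, uniformly over those $j$ for which either of them lies in $I$.*

*Proof.* The remainder in (16) is $O_\prec(n^{-7/5})$, so it suffices to compare $B_t$ with $B_t+\mathcal Y$. Let $E$ run over a grid of mesh $t/2$ in a neighbourhood of $I$, and put $\delta=n^{-3/5}$.

Condition on $V$. Let $(\nu_a,q_a)$ be the eigenpairs of $B$, and let $\mathsf P$ project onto those with $|\nu_a-E|\le\delta$. Regularity at $E+i\delta$ gives

$$
\operatorname{rank}\mathsf P\le Cn\delta,\qquad\sum_{|\nu_a-E|\le\delta}q_a(x)^2=n\langle e_x,\mathsf Pe_x\rangle\le Cn\delta .
$$

By (7), with both indices restricted to this window,

$$
\mathbb E\big[\|\sigma^{-1}\mathsf P\zeta\mathcal R\mathsf P\|_{HS}^2\mid V\big]\le\frac{8t}n\sum_{a,a'}\int q_a^2\,(\mathcal Rq_{a'})^2d\mu\le\frac{Ct}n(n\delta)^2\|\mathcal R\|^2\prec t\delta^2 .
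$$

This matrix is conditionally Gaussian, so $\|\mathsf P\mathcal Y\mathsf P\|\prec\sqrt t\,\delta=n^{-21/20}$.

Now let $u$ be a unit eigenvector of $B_t+\theta\mathcal Y$, $0\le\theta\le1$, with eigenvalue within $t$ of $E$. For $z=E+it$ we have $\|(B_t-z)u\|\le3t$. Apply (R3) with $q=q_a$, and use (17). When $|\nu_a-E|>\delta$, this gives

$$
\langle q_a,u\rangle^2\le9t\operatorname{Im}\langle q_a,(B_t-z)^{-1}q_a\rangle\le18t\operatorname{Im}\frac1{\nu_a-\omega(z)}\le\frac{Ct^2}{(\nu_a-E)^2+\delta^2}.
$$

Summing over $a$,

$$
\|(1-\mathsf P)u\|^2\le Cnt^2\delta^{-1}\operatorname{Im}m_B(E+i\delta)\le Cn^{-1/5}.
$$

Consequently,

$$
|\langle u,\mathcal Yu\rangle|\le\|\mathsf P\mathcal Y\mathsf P\|+2\|\mathcal Y\|\,\|(1-\mathsf P)u\|\prec n^{-21/20}.
$$

As $\theta$ varies, each eigenvalue in question stays within $t$ of one grid point. For almost every $\theta$, its derivative is of the form $\langle u,\mathcal Yu\rangle$. Integrating in $\theta$ completes the proof. ∎

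*Proof of Theorem 5(b).* Put $y_j=s_j/\sigma$. By Proposition 8, the $x_{\ell,j}$ differ from the $y_j$ by a common shift $o(1)$, up to errors $O(n^{-10})$. It suffices to treat the $y_j$.

Fix $f\in C_c^\infty(\mathbb R)$ and a compact interval $I\subset(-2,2)$. Choose a nonnegative $\chi\in C_c^\infty(-1,1)$ whose integer translates sum to one. For $w=n^{-1/10}$, $E\in I$ and an ordered vector $y$, define

$$
\mathcal S_E(y)=\frac1{nw}\sum_{j<n}\chi\Big(\frac{y_j-E}w\Big)f\big(n\rho(E)(y_{j+1}-y_j)\big).
$$

Take $s_0=\sigma E$, and let $y'$ be the ordered spectrum of $B_t$. By (4) and Lemma 16, for the $O(nw)$ indices that contribute,

$$
|y_j-y_j'|\prec w/n+n^{-21/20}.
$$

All partial derivatives of $\mathcal S_E$ are $O(1/w)$. Hence $\mathcal S_E(y)-\mathcal S_E(y')\prec n^{-1/20}$.

By the Hoffman–Wielandt inequality, $\mathcal S_E(y')$ is a Lipschitz function of the standard Gaussian variables in $W$, with constant $O(\sqrt t/w)$. Thus

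$$
\mathcal S_E(y')-\mathbb E[\mathcal S_E(y')\mid V]\prec n^{-7/20}.
$$

To identify the conditional mean, take $\varphi\in C_c^\infty(\mathbb R)$ with integral one, and put

$$
N_{E'}=\sum_{j<n}\varphi\big(n\rho(E)(y_j'-E')\big)f\big(n\rho(E)(y_{j+1}'-y_j')\big).
$$

Then

$$
\mathcal S_E(y')=\frac{\rho(E)}w\int\chi\Big(\frac{E'-E}w\Big)N_{E'}\,dE'+O\Big(\frac1{nw^2}\Big).
$$

Consider any sequence of realizations of $B$ on which the regularity bound for $m_B$ holds, and any $E'=E+O(w)$. By (17) and (R4), the points $n\rho(E)(y_j'-E')$ converge in law to $\mathrm{Sine}_1$, and their local counts have bounded moments. The variable $N_{E'}$ is dominated by a local count and is continuous at simple configurations. Hence $\mathbb E[N_{E'}\mid V]\to\int f\,dp_{\rm GOE}$. Since the sequences were arbitrary, the convergence is uniform.

It follows that, almost surely,

$$
\max_{E\in I\cap w\mathbb Z}\Big|\mathcal S_E(y)-\rho(E)\int f\,dp_{\rm GOE}\Big|\to0 .
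$$

Multiply by $w$, sum over $E\in I\cap w\mathbb Z$, and let $I$ increase to $(-2,2)$. The semicircle law controls the omitted indices. We obtain vague convergence of the spacing distribution to the probability measure $p_{\rm GOE}$, and hence weak convergence. ∎

## Appendix

We prove Proposition 6 using the exponential change of unknown of Hairer and Labbé [HL]. Here $K$ runs over powers of two, and only the bound $C_L\le d_0$ is needed. Put

$$
X_K=(-\Delta)^{-1}(\xi_K-a_{00}),\qquad Z_K=a_{00}+c_K-|\nabla X_K|^2 ,
$$

and note that $c_K=\mathbb E|\nabla X_K|^2$.

The block $X'=X_{2K}-X_K$ has pointwise variance $O(K^{-2})$ and degree at most $2K$. Gaussian tail bounds and Bernstein's inequality show that $X_K$ converges almost surely to a limit $X$, with

$$
\|X-X_K\|_{C^{1/2}}\le CK^{-1/5},\qquad\|\nabla X_K\|_\infty\le CK^{1/30}.
$$

The field $Z_{2K}-Z_K$ is centred and isotropic, with pointwise variance $O(\log K)$. The covariance operator of $\nabla X'$ on $L^2$ has norm $O(K^{-2})$. If $X''$ is either $X_K$ or an independent copy of $X'$, it follows that

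$$
\operatorname{Var}\int Y_{Lm}\nabla X'\cdot\nabla X''\,d\mu\le CK^{-2}\log K .
$$

By Wick's formula, the angular power spectrum of $Z_{2K}-Z_K$ is thus $O(K^{-2}\log K)$. Use this bound for $L\le K$, and the pointwise variance for $L>K$. We get

$$
\mathbb E\|Z_{2K}-Z_K\|_{H^{-1/4}}^2\le CK^{-1/2}\log K .
$$

Hence $Z_K$ converges almost surely to a limit $Z$, with $\|Z-Z_K\|_{H^{-1/4}}\le CK^{-1/5}$.

Under the substitution $\psi=e^{-X_K}v$, integration by parts turns the quadratic form of $\mathbf H_K$ and the inner product into

$$
\mathfrak a_K(v,w)=\int e^{-2X_K}\nabla v\cdot\nabla w\,d\mu+\langle Z_K,e^{-2X_K}vw\rangle,\qquad\mathfrak b_K(v,w)=\int e^{-2X_K}vw\,d\mu .
$$

Define $\mathfrak a$ and $\mathfrak b$ in the same way from $X$ and $Z$.

Functions in $C^{1/2}$ are multipliers of $H^{1/4}$, and in dimension two

$$
\|vw\|_{H^{1/4}}\le C\|v\|_{H^{5/8}}\|w\|_{H^{5/8}}. \tag{19}
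$$

By interpolation, for large $C$ the forms $\mathfrak a+C\mathfrak b$ and $\mathfrak a_K+C\mathfrak b_K$ are uniformly equivalent to the $H^1$ inner product. Moreover, $\mathfrak a-\mathfrak a_K=O(K^{-1/5})$ on $H^1$, and $\mathfrak b-\mathfrak b_K=O(K^{-1/5})$ on $L^2$.

Let $\mathbf H$ be the operator defined by $\mathfrak a$ through $\psi=e^{-X}v$. These bounds give norm resolvent convergence and compactness of the resolvent. They also give (i), by the min–max principle.

Let $\psi=e^{-X}v$ be a normalized eigenfunction with eigenvalue $\Lambda\ge1$. Then $\|v\|_{H^1}\le C\sqrt\Lambda$, and

$$
-\operatorname{div}(e^{-2X}\nabla v)=e^{-2X}(\Lambda-Z)v .
$$

By (19) and the embedding $W^{1,3/2}\subset H^{5/8}$, the right side has norm at most $C\Lambda^{3/2}$ in $W^{-1,3}$. Elliptic regularity for continuous coefficients gives

$$
\|v\|_{C^{1/3}}\le C\|v\|_{W^{1,3}}\le C\Lambda^{3/2}.
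$$

Put $\psi'=e^{-X_K}v$. For $f\in H^1$,

$$
\langle(\mathbf H_K-\Lambda)\psi',f\rangle=\big((\mathfrak a_K-\mathfrak a)-\Lambda(\mathfrak b_K-\mathfrak b)\big)(v,e^{X_K}f)=O\big(K^{-1/5+1/30}\Lambda^{3/2}\|f\|_{H^1}\big).
$$

Together with the bound on $X-X_K$, this proves (ii).

Finally, let $\Omega$ be a nodal domain of $\psi$, and put $w=v\mathbf 1_\Omega\in H^1$. Testing the equation with $w$ gives $\mathfrak a(w,w)=\Lambda\mathfrak b(w,w)$, so $\|w\|_{H^1}\le C\sqrt\Lambda\|w\|$. By Ladyzhenskaya's inequality,

$$
\|w\|^2\le\mu(\Omega)^{1/2}\|w\|_{L^4}^2\le C\mu(\Omega)^{1/2}\sqrt\Lambda\,\|w\|^2 .
$$

This proves (iii). ∎
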